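\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks
\parskip=\medskipamount
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\F{\mathbb F}
\def\kk{\Bbbk}

\begin{document}
\title[A modular Szemer\'edi--Trotter theorem for algebraic curves]
{A MODULAR SZEMER\'EDI--TROTTER THEOREM FOR ALGEBRAIC CURVES\\ \ \\
INCIDENCES MODULAIRES POUR LES COURBES ALG\'EBRIQUES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an absolutely irreducible plane curve over $\F_p$ that is
neither a line nor the graph of a M\"obius map. We prove that the translates of
$\Gamma$ by $S\times T$, for arbitrary sets $S,T$ of size $p^\ve$, have the
expected number of incidences with every Cartesian product, up to a power
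saving. As a consequence, bilinear forms in the exponential sums along
$\Gamma$ have cancellation beyond the P\'olya--Vinogradov range.

\medskip\noindent{\sc R\'esum\'e.}
Nous obtenons une formule asymptotique, avec gain d'une puissance, pour les
incidences entre un produit cart\'esien de $\F_p^2$ et un petit nombre de
translat\'ees d'une courbe alg\'ebrique.
\end{abstract}
\maketitle

\section*{Version fran\c caise abr\'eg\'ee}

Le th\'eor\`eme d'incidence de Bourgain \cite{B} s'applique \`a de tr\`es
petites familles d'hyperboles, gr\^ace \`a l'expansion dans $SL_2(p)$.
Nous traitons les translat\'ees de toutes les autres courbes non lin\'eaires,
pour lesquelles un tel groupe fait d\'efaut, et nous obtenons le terme
principal exact. En composant la courbe avec sa transpos\'ee, on produit une
grande famille de courbes distinctes. Un polyn\^ome auxiliaire et un
d\'eterminant de Casorati montrent ensuite que peu d'entre elles ont beaucoup
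de translat\'ees anormalement riches.

\section{Introduction and statement of the results}

Bourgain \cite{B} obtained a power saving for the incidences between a grid
$A\times A\subset\F_p^2$ and a family of hyperbolas $cxy-ax+dy-b=0$. The family
may have as few as $|A|^\ve$ members. This is possible because these curves
form a group under composition, so that the expansion theory of $SL_2(p)$
\cite{H,B-G} applies. Shkredov \cite{Sh} used the same theory to get asymptotic
formulae for the translates of a single hyperbola.

Our main result is such a formula for every other nonlinear curve. The
constants $c>0$ and $C_0\geq1$ are absolute, as are implied constants without a
subscript.

\begin{proposition}\label{P1}
Let $G\in\F_p[x,y]$ be absolutely irreducible of degree $d$, with degree at
least $2$ in one of the variables, and let $\Gamma$ be the curve $G=0$. Let
$N\geq2$, $r\geq1$, and let $A,B,S,T\subset\F_p$ satisfy
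\begin{equation}\label{hyp}
|S|,|T|\geq N,\qquad |A|\leq N^r.
\end{equation}
Then the number of $(a,b,s,t)\in A\times B\times S\times T$ with
$(a+s,b+t)\in\Gamma$ is
\begin{equation}\label{main}
\frac{|A||B||S||T|}{p}+O\Big(d^2N^{-c/r^2}\sqrt{|A||B|}\,|S||T|\Big).
\end{equation}
Moreover, define matrices indexed by $\F_p$ by
$$
U(a,b)=\frac{|\{(s,t)\in S\times T:(a+s,b+t)\in\Gamma\}|}{|S||T|},
\qquad J(a,b)=\frac1p .
$$
If $|S|,|T|\geq N$ and $p\leq N^r$, then in operator norm
\begin{equation}\label{op}
\|U-J\|\ll d^2N^{-c/r^2}.
\end{equation}
\end{proposition}

The curves left out are the lines, for which the statement is false, and the
hyperbolas of \cite{B}. For $|S|,|T|\geq p^\ve$ the saving is $p^{-c\ve^3}$.

For comparison, Weil's bound gives \eqref{main} with an error
$O(d^2\sqrt{p|A||B||S||T|})$, which is a saving only if $|S||T|>p$. The same
square-root threshold appears in He's estimates \cite{He} for graphs of
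rational functions. The Szemer\'edi--Trotter bound for lines in $\F_p^2$ was
recently proved by Lewko \cite{L} and by Miao and Xie \cite{M-X}, and bounds
for curves followed in \cite{LQ,M-W}. These bounds are never smaller than the
number of points, so they say nothing here once $|A|=|B|\geq|S||T|$. In
characteristic zero, upper bounds in such unbalanced ranges are studied in
\cite{B-Z}.

The role of the group is taken over by the next statement. Note that the
threshold in \eqref{h1} is asymptotically the average $|P|/p$.

\begin{proposition}\label{P2}
Let $G\in\F_p[x,y,\theta_1,\dots,\theta_n]$, $n\geq1$, have degree at most $d$.
Let $\Theta\subset\F_p^n$ be such that the polynomials $G(x,y,\theta)$,
$\theta\in\Theta$, are absolutely irreducible, involve both $x$ and $y$, and
define distinct curves $\Gamma_\theta$. Let $Q\geq\max(d,n,10)$ be an integer.
Suppose that $\emptyset\neq P\subset\F_p^2$, $S,T\subset\F_p$ and $M>0$ satisfy
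\begin{gather}
M\geq\Big(1+\frac1Q\Big)\frac{|P|}p,\qquad M^2\geq\frac{|P|}Q,\label{h1}\\
|S|,|T|\geq Q^{C_0n},\label{h2}
\end{gather}
and that for every $\theta\in\Theta$
\begin{equation}\label{h3}
\big|\{(s,t)\in S\times T:\ |(\Gamma_\theta+(s,t))\cap P|\geq M\}\big|
\geq\frac{|S||T|}Q .
\end{equation}
Then
\begin{equation}\label{few}
|\Theta|\leq Q^{C_0n}\frac{|P|}M .
\end{equation}
\end{proposition}

\begin{corollary}\label{C3}
Let $\mathcal C$ be a set of at least $p^{1+\ve}$ absolutely irreducible plane
curves over $\F_p$ of degree at most $d$, none of them a horizontal or vertical
line. Let $|S|,|T|\geq p^\ve$. For every $P\subset\F_p^2$, the average of
$|(\Gamma+(s,t))\cap P|$ over $\mathcal C\times S\times T$ is
$$
\frac{|P|}p+O_d\big(p^{1-c\ve/d^2}\big).
$$
\end{corollary}

The exponent $1$ in the size of $\mathcal C$ cannot be lowered, since $P$ may
be the union of all the translates. Nor can the translations be omitted: the
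rational points of all the curves $y=g(x)^2$ lie in one set of density about
$1/2$.

Write $e_p(x)=e^{2\pi ix/p}$. For $\Gamma$ as in Proposition \ref{P1}, put
$K(0,0)=0$ and otherwise
$$
K(m,n)=p^{-1/2}\sum_{(x,y)\in\Gamma(\F_p)}e_p(mx+ny).
$$

\begin{corollary}\label{C4}
Let $0<\ve<1$ and let $I_1,I_2\subset\F_p$ be intervals of length at most
$p^{1-\ve}$. For all complex $\alpha_m,\beta_n$,
\begin{equation}\label{bil}
\Big|\sum_{m\in I_1}\sum_{n\in I_2}\alpha_m\beta_nK(m,n)\Big|
\ll d^2p^{\frac12-c\ve^3}\|\alpha\|_2\|\beta\|_2 .
\end{equation}
\end{corollary}

For $|I_1|=|I_2|=p^{1/2}$, Weil's bound and completion both give only
$p^{1/2}$. Thus \eqref{bil} is nontrivial at, and somewhat below, the
P\'olya--Vinogradov threshold. Savings there are known for Kloosterman sums
\cite{K-M-S,Sh} and for trace functions of a monomial in $m,n$
\cite{F-K-M-S}. Corollary \ref{C4} needs no multiplicative structure. For
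instance, it applies to $\sum_xe_p(mx+nf(x))$ for every rational function $f$
of bounded degree at least $2$.

Several ideas in the proofs are borrowed. We pass to a high power of the
operator, as in \cite{B}. The auxiliary polynomial depends both on the point
and on the curve through it, as in \cite{L} and in the hidden-derivative form
\cite{BCPZZ} of Guruswami--Sudan interpolation \cite{G-S}. The Casorati
determinant plays the part of the folded Wronskian of \cite{G-K}, and our use
of $y^p-y$ is in the spirit of Stepanov's method. We treat only families that
contain translations. An analogue of \eqref{op} for a general one-parameter
family of curves is not proved here.

\section{Preliminaries}

Let $\kk=\overline{\F}_p$, let $\xi$ be transcendental over $\kk$, and let
$\Omega$ be an algebraic closure of $\kk(\xi)$.

Consider an absolutely irreducible plane curve of degree at most $D<p$ whose
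equation involves both variables. It has at most $D^2$ singular points. Each
coordinate, viewed as a function on the smooth model, has at most $2D^2$ finite
branch points, since these are roots of the resultant of the equation and one
of its partial derivatives. If the curve is defined over $\F_p$, then by Weil's
theorem it has $p+O(D^2\sqrt p)$ rational points.

In the following three lemmas, $k$ is an algebraically closed field of
characteristic $p$.

\begin{lemma}\label{disj}
An extension of $k(z)$ of degree $e$, $1<e<p$, has a finite branch point. Two
extensions of $k(z)$ of degree less than $p$ with no common finite branch point
are linearly disjoint.
\end{lemma}

\begin{proof}
For a tame extension of degree $e$ and genus $g$ that is unramified outside
$\infty$, Hurwitz's formula gives $2g-2\leq-2e+(e-1)$, so $e=1$. This proves
the first claim. In the second, the two Galois closures have degree prime to
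$p$ and the same branch points as the original fields. Their intersection is
therefore tame and unramified outside $\infty$, hence equal to $k(z)$. Galois
extensions with trivial intersection are linearly disjoint.
\end{proof}

\begin{lemma}\label{cas}
Let $f_1,\dots,f_\ell\in k[y]$ be linearly independent of degree less than $p$,
and let $t_1,\dots,t_\ell\in k$ be distinct. Then $\det(f_i(y+t_j))\neq0$ in
$k[y]$.
\end{lemma}

\begin{proof}
We may take the $f_i$ monic of distinct degrees $d_i<p$. By column operations,
replace $f_i(y+t_j)$ with the divided difference of $f_i$ at
$y+t_1,\dots,y+t_j$. This equals $\binom{d_i}{j-1}y^{d_i-j+1}$ plus terms of
lower degree. So the coefficient of $y^{\sum d_i-\binom\ell2}$ in the new
determinant is
$$
\det\binom{d_i}{j-1}
=\frac{\prod_{i<i'}(d_{i'}-d_i)}{\prod_{j\leq\ell}(j-1)!},
$$
which is not divisible by $p$.
\end{proof}

Call an irreducible subvariety of $k\times k^\nu$, with coordinates $(y,z)$,
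\emph{horizontal} if $y$ is not constant on it.

\begin{lemma}\label{bez}
Let $Z\subset k\times k^\nu$ be defined by polynomials of degree at most $D$ in
$y$ and at most $\rho$ in $z$, where $D,\rho\geq1$. Then $Z$ has at most
$(\nu+1)D\rho^\nu$ irreducible components, and at most $\rho^\nu$ of them are
horizontal.
\end{lemma}

\begin{proof}
A linear section of a projective variety has no more components than the degree
of the variety \cite[Example 12.3.1]{F}. Apply this to
$\mathbb P^1\times\mathbb P^\nu$ embedded by the forms of bidegree $(D,\rho)$.
For the horizontal components, apply it to the fibre over a generic $y$, using
the Veronese embedding of $\mathbb P^\nu$ of degree $\rho^\nu$.
\end{proof}

\section{Proof of Proposition \ref{P1}}

We assume Proposition \ref{P2}, which is proved in the next section. Put
$$
k=2\lceil r\rceil+3,\qquad m=2k,\qquad D=(2d)^m,\qquad
Q=\lfloor N^{1/(4C_0m)}\rfloor .
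$$
The number to be estimated is $|S||T|\langle U1_B,1_A\rangle$. The row and
column sums of $U$ are at most $d$, so $\|U-J\|\leq d+1$. If $Q<D^{32}$, then
$N^{c/r^2}\leq2d$ for small enough $c$, and there is nothing to prove. Hence we
assume
\begin{equation}\label{sizes}
Q\geq D^{32},\qquad p\geq N\geq Q^{40}.
\end{equation}

\subsection*{Composing the curve}
Let $G_j(z,z')$ be $G(z,z')$ for odd $j$ and $G(z',z)$ for even $j$. Given
$\tau\in\F_p^{m-1}$, a \emph{chain} is a solution $(z_0,\dots,z_m)$ of
$$
G_1(z_0,z_1)=0,\qquad G_{j+1}(z_j+\tau_j,z_{j+1})=0\quad(1\leq j<m).
$$
At most $d^m$ chains start from any given $z_0$. Let $\delta_j$ be the degree
of $G_j$ in $z'$ and let $e_j=\delta_1\cdots\delta_j$. Define $R_1=G$ and
$$
R_{j+1}(x,y)=\operatorname{Res}_z\big(R_j(x,z),\,G_{j+1}(z+\tau_j,y)\big),
$$
where the first polynomial is given formal degree $e_j$. By induction, $R_j$
has degree at most $e_j$ in $y$ and total degree at most $(2d)^j$ in
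$(x,y,\tau)$. Let $\Gamma_\tau$ be the curve $R_m=0$.

\begin{lemma}\label{comp}
There is a set of \emph{regular} $\tau$ with the following properties. In
\emph{(ii)} and \emph{(iii)} the $\tau_j$ are independent random variables,
each taking any given value with probability at most $1/N$.
\begin{enumerate}
\item[(i)] For regular $\tau$, the polynomial $R_m$ is absolutely irreducible
and involves both $x$ and $y$. Every chain has $(z_0,z_m)\in\Gamma_\tau$, and
each smooth point of $\Gamma_\tau$ arises from at most one chain.
\item[(ii)] The probability that $\tau$ is not regular is at most $D^4/N$.
\item[(iii)] For any curve $\Gamma'$, the probability that $\tau$ is regular
and $\Gamma_\tau=\Gamma'$ is at most $(D^4/N)^{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the partial chains $(\xi,z_1,\dots,z_j)$ over $\Omega$. All their
coordinates are transcendental over $\kk$. We impose conditions on
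$\tau_1,\tau_2,\dots$ in turn so that the following holds for each $j$.

\begin{quote}
The polynomial $R_j$ is irreducible over $\kk$. There are $e_j$ partial chains,
they are conjugate over $\kk(\xi)$, and their last coordinates are distinct and
are the roots of $R_j(\xi,\cdot)$.
\end{quote}

\noindent This is true for $j=1$. Assume it for $j$. Then $R_j$ involves both
variables, and the field $L_j=\kk(\xi,z_1,\dots,z_j)$ equals $\kk(\xi,z_j)$.
We require of $\tau_j$ that
\begin{enumerate}
\item[(a)] the extensions $L_j$ and $\kk(z_j,z_{j+1})$ of $\kk(z_j)$ have no
common finite branch point;
\item[(b)] for distinct roots $z,\tilde z$ of $R_j(\xi,\cdot)$, the polynomials
$G_{j+1}(z+\tau_j,\cdot)$ and $G_{j+1}(\tilde z+\tau_j,\cdot)$ have no common
root.
\end{enumerate}
Call $\tau$ regular if these conditions hold at every step.

The finite branch points of the second extension in (a) form a fixed set
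translated by $-\tau_j$. So (a) excludes at most $4D^2d^2$ values of $\tau_j$.
A common root $y$ in (b) gives a point $(z+\tau_j,y)$ lying on both the curve
$G_{j+1}=0$ and its translate by $(z-\tilde z,0)$. These two curves are
distinct, since otherwise they would contain $p>d$ points of a horizontal line.
So (b) excludes at most $D^2d^2$ values. As $5mD^2d^2\leq D^4$, this will give
(ii).

By (a) and Lemma \ref{disj}, $G_{j+1}(z_j+\tau_j,\cdot)$ is irreducible over
$L_j$. Thus the $e_{j+1}$ extended chains are conjugate. By (b) their last
coordinates are distinct, and they are the roots of $R_{j+1}(\xi,\cdot)$. So
$R_{j+1}$ is irreducible over $\kk(x)$. It has no factor $x-x_0$, because the
nonzero polynomial $R_j(x_0,\cdot)\in\kk[z]$ cannot vanish at a root $z$ of
$G_{j+1}(z+\tau_j,y)$ when $y$ is transcendental. By Gauss's lemma the
induction is complete.

The variety of chains in $\kk^{m+1}$ is defined by $m$ equations and has finite
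fibres over $z_0$. Each of its components is therefore a curve dominating the
$z_0$-line. For regular $\tau$ it follows that this variety is irreducible,
with function field $L_m=\kk(\Gamma_\tau)$. Every chain is the centre of a
place of $L_m$, and a smooth point of $\Gamma_\tau$ is the centre of only one
place. This proves (i).

For (iii) we may assume that $\Gamma'$ is one of the regular $\Gamma_\tau$. Let
$\Sigma\subset\mathbb P^1(\kk)$ be the branch locus of $x$ on $\Gamma'$, so
that $|\Sigma|\leq2D^2+1$. By the hypothesis on $G$, at least $k-1$ indices
$1\leq j<m$ have $\delta_{j+1}\geq2$. For such a $j$, use Lemma \ref{disj} to
fix a finite branch point $b$ of the first coordinate on $G_{j+1}=0$.

Suppose that $\tau$ is regular and $\Gamma_\tau=\Gamma'$. Take a place
$\mathfrak p$ of $L_j$ with $z_j(\mathfrak p)=b-\tau_j$. By (a), the completion
of $L_j$ at $\mathfrak p$ equals that of $\kk(z_j)$, and
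$G_{j+1}(z_j+\tau_j,\cdot)$ does not split over it. Hence $L_{j+1}/L_j$ is
ramified above $\mathfrak p$, and so $z_0(\mathfrak p)\in\Sigma$. The field
$L_j$ depends only on $\tau_1,\dots,\tau_{j-1}$, and it has at most
$D|\Sigma|\leq D^4$ places above $\Sigma$. So, given $\Gamma'$ and
$\tau_1,\dots,\tau_{j-1}$, there are at most $D^4$ possibilities for
$\tau_j=b-z_j(\mathfrak p)$. This proves (iii).
\end{proof}

\subsection*{An upper bound for a high power}
Let $H=UU^*$. We claim that, for nonempty $A,B\subset\F_p$ with
$\lambda=\max(|A|,|B|)\leq N^r$,
\begin{equation}\label{upper}
\langle H^k1_B,1_A\rangle\leq\frac{|A||B|}p+O(Q^{-1/2}\lambda).
\end{equation}

Take independent uniform $s_1,\dots,s_m\in S$ and $t_1,\dots,t_m\in T$. Put
$\tau_j=t_{j+1}-t_j$ for odd $j$ and $\tau_j=s_{j+1}-s_j$ for even $j$. Then
$s_1,s_m,\tau_1,\dots,\tau_{m-1}$ are independent. Expanding the matrix product
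shows that the left side of \eqref{upper} is the expected number of
$\F_p$-rational chains with $z_0\in A+s_1$ and $z_m\in B+s_m$. This number is
always at most $D\lambda$.

Apply Proposition \ref{P2} to the polynomial $R_m$, with $P=A\times B$, with
both sets of translations equal to $-S$, and with
$$
M=\Big(1+\frac1Q\Big)\frac{|A||B|}p+Q^{-1/2}\lambda .
$$
It shows that at most $Q^{C_0m+1/2}\lambda\leq N^{r+1/2}$ distinct curves
$\Gamma_\tau$, with $\tau$ regular, satisfy \eqref{h3}. By Lemma
\ref{comp}(iii), the probability that $\tau$ is regular and gives one of them
is at most
$$
N^{r+1/2}N^{-(k-1)/2}\leq N^{-1/2}.
$$
Together with Lemma \ref{comp}(ii), this shows that outside an event of
probability $O(1/Q)$, the parameter $\tau$ is regular and $\Gamma_\tau$ has
fewer than $M$ points in $(A+s_1)\times(B+s_m)$.

Each smooth point accounts for at most one chain. There are at most $D^2$
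singular points. Each accounts for at most $D$ chains and, given $\tau$, has
its first coordinate in $A+s_1$ with probability at most $\lambda/N$. The
expectation is therefore at most $M+O(D\lambda/Q)+D^3\lambda/N$, and
\eqref{upper} follows from \eqref{sizes}.

\subsection*{Small sets}
Suppose that $0<|A|\leq\min(N^r,\sqrt p)$. Since $H$ is positive semidefinite,
Jensen's inequality and \eqref{upper} give
$$
\Big(\frac{\|U^*1_A\|_2^2}{|A|}\Big)^k
\leq\frac{\langle H^k1_A,1_A\rangle}{|A|}\ll Q^{-1/2}.
$$
Hence $\langle U1_B,1_A\rangle\ll Q^{-1/(4k)}\sqrt{|A||B|}$ for every $B$. Also
$|A||B|/p\leq p^{-1/4}\sqrt{|A||B|}$. This proves \eqref{main} in this case.

If $\sqrt p<|A|\leq N^r$, then $p\leq N^{2r}$, and \eqref{main} follows from
\eqref{op} with $2r$ in place of $r$. It remains to prove \eqref{op}.

\subsection*{The operator norm}
Let $p\leq N^r$, so that \eqref{upper} holds for all $A,B$. Put $E=H^k-J$. By
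Jensen's inequality, Cauchy--Schwarz and Weil's theorem,
$$
\frac{\langle H^k1,1\rangle}p\geq\Big(\frac{\langle U1,1\rangle}p\Big)^{m}
=\Big(\frac{|\Gamma(\F_p)|}p\Big)^m\geq1-O(Q^{-1/2}).
$$
The complement of $A\times B$ is a disjoint union of two Cartesian products.
Applying \eqref{upper} to these gives
$\langle E1_B,1_A\rangle\geq-O(pQ^{-1/2})$. We also have
$\langle E1_B,1_A\rangle\geq-\lambda^2/p$. The geometric mean of the two lower
bounds, together with \eqref{upper}, yields
$|\langle E1_B,1_A\rangle|\ll Q^{-1/4}\lambda$. The same quantity is trivially
at most $D\min(|A|,|B|)$. Hence
\begin{equation}\label{cut}
|\langle E1_B,1_A\rangle|\ll
Q^{-1/32}\max(|A|,|B|)^{1/4}\min(|A|,|B|)^{3/4}.
\end{equation}

Given a real function $\vp$, order $\F_p$ by decreasing $|\vp|$. Let $A_i$
consist of the points whose rank lies in $[2^i,2^{i+1})$, and let $a_i$ be the
maximum of $|\vp|$ on $A_i$. Then $\sum2^ia_i^2\leq3\|\vp\|_2^2$. The function
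$\vp1_{A_i}$ is $a_i$ times an average of differences of indicators of subsets
of $A_i$. So \eqref{cut} gives
$$
|\langle E\vp,\vp\rangle|\ll
Q^{-1/32}\sum_{i,j}a_ia_j2^{(i+j)/2}2^{-|i-j|/4}\ll Q^{-1/32}\|\vp\|_2^2 .
$$
If $\vp$ is a unit vector of mean zero, then
$\|U^*\vp\|_2^{2k}\leq\langle H^k\vp,\vp\rangle=\langle E\vp,\vp\rangle$. Thus
$\|(I-J)U\|\ll Q^{-1/(64k)}$. Exchanging the two coordinates gives the same
bound for $\|U(I-J)\|$. Finally,
$$
U-J=(I-J)U+JU(I-J)+\Big(\frac{|\Gamma(\F_p)|}p-1\Big)J,
$$
and \eqref{op} follows. \qed

\section{Proof of Proposition \ref{P2}}

Call $(\theta,s,t)$ \emph{rich} if $|(\Gamma_\theta+(s,t))\cap P|\geq M$. We
may assume $\Theta\neq\emptyset$, so that $|P|\geq M$. Given $\theta$, $s$ and
a point of $P$, at most $d$ values of $t$ put that point on
$\Gamma_\theta+(s,t)$. Hence $M|T|/Q\leq d|P|\leq Q^2M^2$, and so
$$
M\geq|T|/Q^3 .
$$
Taking $C_0$ large, we may thus assume that $M$, $|S|$, $|T|$ and $p$ exceed
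each of the quantities $Q^{O(n)}$ with which they are compared below. At the
cost of a factor $d$ in \eqref{few}, we may also assume that all
$G(x,y,\theta)$, $\theta\in\Theta$, have the same degree $e$ in $y$.

Put
$$
\nu=n+2,\qquad\eta=\frac1{10Q},\qquad a=Q^7,\qquad\rho_1=Q^{16},
$$
and write $z=(\theta,u,v)$. For $\Theta'\subset\Theta$ let
$$
\mathcal Y(\Theta')=\{(\theta,u,v):\theta\in\Theta',\
(u,v)\in\Gamma_\theta(\kk)\}\subset\kk^\nu .
$$
Let $h_{\Theta'}(\rho)\leq(\rho+1)^\nu$ be the dimension of the space of
functions on $\mathcal Y(\Theta')$ given by polynomials of degree at most
$\rho$. We shall show that every nonempty $\Theta'\subset\Theta$ has a subset
$\Theta''$ with
\begin{equation}\label{step}
h_{\Theta''}(\rho_1)<h_{\Theta'}(\rho_1),\qquad
|\Theta'\setminus\Theta''|\leq Q^{O(n)}\frac{|P|}M .
\end{equation}
Starting from $\Theta$, we reach the empty set after at most $(\rho_1+1)^\nu$
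applications of \eqref{step}. This gives \eqref{few}.

\subsection*{The auxiliary polynomial}
Write $h=h_{\Theta'}$. Since $(1+\eta)^{Q^8-1}>(\rho_1+1)^\nu$ and
$ad\leq Q^8$, some positive multiple $\rho<\rho_1$ of $Q^8$ satisfies
\begin{equation}\label{hilb}
h(\rho+ad)\leq(1+\eta)h(\rho).
\end{equation}
Let $V$ be an $h(\rho)$-dimensional space of polynomials in $z$ of degree at
most $\rho$ that restricts injectively to $\mathcal Y(\Theta')$. Put
$$
D_1=\Big\lfloor(1-2\eta)\frac{aM}e\Big\rfloor,\qquad
D_2=\Big\lceil(1+10\eta)\frac{e|P|}M\Big\rceil .
$$
By \eqref{h1},
\begin{equation}\label{D2}
D_2\leq ep,\qquad D_2\leq3d\frac{|P|}M\leq3Q^2M .
\end{equation}
Moreover,
\begin{equation}\label{count}
D_1D_2\geq(1-3\eta)(1+10\eta)a|P|>(1+\eta)a|P| .
\end{equation}

Let $G_u,G_v$ be the partial derivatives of $G(u,v,\theta)$, and consider the
derivation
$$
\mathcal D=G_v(\partial_x+\partial_u)-G_u(\partial_y+\partial_v)
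$$
of $\kk[x,y,z]$. It raises the degree in $z$ by at most $d$. We look for
$$
F(x,y,z)=\sum_{i<D_1}\sum_{j<D_2}x^iy^j\vp_{ij}(z),\qquad\vp_{ij}\in V,
$$
such that
\begin{equation}\label{cond}
\mathcal D^jF=0\quad\text{on }P\times\mathcal Y(\Theta')\qquad(0\leq j<a).
\end{equation}
These are at most $a|P|h(\rho+ad)$ linear conditions on $D_1D_2h(\rho)$
unknowns. By \eqref{hilb} and \eqref{count} there is a solution $F\neq0$.

Let $\Theta''$ consist of those $\theta\in\Theta'$ for which every $\vp_{ij}$
vanishes on $\{\theta\}\times\Gamma_\theta$. Some $\vp_{ij}$ is nonzero on
$\mathcal Y(\Theta')$, so the first part of \eqref{step} holds.

We claim that if $\theta\in\Theta'$ and $(\theta,s,t)$ is rich, then
\begin{equation}\label{van}
f(u,v):=F(u+s,v+t,\theta,u,v)=0\quad\text{on }\Gamma_\theta .
\end{equation}
Indeed, the substitution $x=u+s$, $y=v+t$ turns $\mathcal D$ into
$G_v\partial_u-G_u\partial_v$. This vector field is tangent to $\Gamma_\theta$
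and is nonzero at its smooth points. As $a<p$, \eqref{cond} shows that $f$
vanishes to order at least $a$ at each of at least $M-d^2$ smooth points. On
the other hand, the function $u$ has degree $e$ on $\Gamma_\theta$, and $v$ has
degree at most $d$. So the number of poles of $f$, with multiplicity, is at
most
$$
e(D_1+\rho)+d(D_2+\rho)\leq(1-2\eta)aM+3Q^3M+2Q^{17}<a(M-d^2).
$$
This proves \eqref{van}.

\subsection*{Separating the Frobenius}
Since $D_2\leq ep$, we can write
$$
F(x,y,z)=\tilde F(x,y,y^p-y,z),
$$
where $\tilde F(x,Y,w,z)$ has degree less than $p$ in $Y$, less than $e$ in
$w$, and at most $\rho$ in $z$. For $t\in\F_p$ we then have
\begin{equation}\label{shift}
F(x,y+t,z)=\tilde F(x,y+t,y^p-y,z).
\end{equation}

We now set $x=\xi$ and work in $\Omega\times\Omega^\nu$. Define
\begin{align*}
Z_t&=\{(y,z):F(\xi,y+t,z)=0\},\\
\mathcal B&=\{(y,z):\tilde F(\xi,Y,y^p-y,z)=0\text{ in }\Omega[Y]\}.
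\end{align*}
For $\theta\in\Theta'$ and $s\in\F_p$, choose $v_{\theta,s}\in\Omega$ with
$(\xi-s,v_{\theta,s})\in\Gamma_\theta$. Let $\zeta_{\theta,s}$ be the point
with coordinates
$$
y=v_{\theta,s},\qquad z=(\theta,\xi-s,v_{\theta,s}).
$$
By \eqref{van},
\begin{equation}\label{inZ}
\zeta_{\theta,s}\in Z_t\quad\text{whenever $(\theta,s,t)$ is rich.}
\end{equation}
The next lemma uses the horizontal translations, and the one after it uses the
vertical translations.

\begin{lemma}\label{base}
If $\theta\in\Theta'\setminus\Theta''$, then $\zeta_{\theta,s}\in\mathcal B$
for at most $d^2(\rho+d)$ values of $s\in\F_p$.
\end{lemma}

\begin{proof}
Since $\theta\notin\Theta''$ and $\xi$ is transcendental, some power of $Y$ in
$\tilde F(\xi,Y,w,\theta,u,v)$ has a coefficient $\sum_{l<e}w^l\psi_l(u,v)$ in
which the $\psi_l\in\Omega[u,v]$ do not all vanish on $\Gamma_\theta$. Put
$\omega=\xi^p-\xi$ and
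$$
X=\{(u,v,v')\in\Omega^3:G(u,v,\theta)=G(u+\omega,v',\theta)=0\}.
$$
The finite branch points of $u$ on $\Gamma_\theta$ lie in $\kk$, while
$\omega\notin\kk$. By Lemma \ref{disj}, $G(u+\omega,v',\theta)$ is irreducible
of degree $e$ in $v'$ over $\Omega(\Gamma_\theta)$. Every component of $X$ is a
curve dominating the $u$-line. Hence $X$ is an irreducible curve, of degree at
most $d^2$, and
$$
\sum_{l<e}(v'-v)^l\psi_l(u,v)
$$
does not vanish identically on it. By B\'ezout's theorem this polynomial has at
most $d^2(\rho+d)$ zeros on $X$.

For $s\in\F_p$ we have $(\xi-s)^p=(\xi-s)+\omega$. As $\Gamma_\theta$ is
defined over $\F_p$, the point $(\xi-s,v_{\theta,s},v_{\theta,s}^p)$ lies on
$X$. If $\zeta_{\theta,s}\in\mathcal B$, this point is one of the zeros just
counted. Different $s$ give different points.
\end{proof}

\begin{lemma}\label{hor}
A horizontal variety $W\not\subset\mathcal B$ is contained in $Z_t$ for fewer
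than $d(\rho+1)^\nu$ values of $t\in\F_p$.
\end{lemma}

\begin{proof}
Regard $\tilde F(\xi,Y,w,z)$ as a polynomial in $(w,z)$. Let
$f_1,\dots,f_\ell\in\Omega[Y]$ be a basis for the span of its coefficients.
Then $\ell\leq d(\rho+1)^\nu$ and $\deg f_i<p$. On $W$ we have
$$
\tilde F(\xi,Y,y^p-y,z)=\sum_ic_if_i(Y),\qquad c_i\in\Omega(W),
$$
and the $c_i$ are not all zero because $W\not\subset\mathcal B$. If
$W\subset Z_t$, then \eqref{shift} gives $\sum c_if_i(y+t)=0$ in $\Omega(W)$.
If this held for $\ell$ distinct values $t_j$, then $\det(f_i(y+t_j))$ would
vanish in $\Omega(W)$. Since $y\in\Omega(W)$ is transcendental over $\Omega$,
this contradicts Lemma \ref{cas}.
\end{proof}

\subsection*{Counting the curves}
Let $\theta\in\Theta'\setminus\Theta''$. Call $s\in S$ \emph{good} for $\theta$
if $\zeta_{\theta,s}\notin\mathcal B$ and $(\theta,s,t)$ is rich for at least
$|T|/(2Q)$ values $t\in T$. By \eqref{h3} and Lemma \ref{base}, at least
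$|S|/(4Q)$ values of $s$ are good for $\theta$. So we can fix one $s$ that is
good for every $\theta$ in a set $\Theta^*$ with
$$
|\Theta^*|\geq\frac{|\Theta'\setminus\Theta''|}{4Q}.
$$
The numbers $v_{\theta,s}$, $\theta\in\Theta^*$, are distinct, because distinct
irreducible curves over $\kk$ meet only in points of $\kk^2$.

Fix $\theta\in\Theta^*$ and put $\zeta=\zeta_{\theta,s}$. We choose
$t_1,\dots,t_{\nu+1}\in T$ in turn so that $(\theta,s,t_j)$ is rich and
$Z_{t_j}$ contains no horizontal component of
$Z_{t_1}\cap\dots\cap Z_{t_{j-1}}$ through $\zeta$. For $j=1$ this intersection
is the whole space. No component through $\zeta$ is contained in $\mathcal B$.
By Lemmas \ref{bez} and \ref{hor}, the number of choices at each step is
therefore at least
$$
\frac{|T|}{2Q}-d\rho^\nu(\rho+1)^\nu\geq\frac{|T|}{4Q}.
$$

By \eqref{inZ}, $\zeta$ lies on all these intersections. A horizontal component
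through $\zeta$ at one step is a proper subvariety of such a component at the
previous step, so the largest dimension of these components drops each time.
After $\nu+1$ steps none is left. Hence $v_{\theta,s}$ is the constant value of
$y$ on some component of $Z_{t_1}\cap\dots\cap Z_{t_{\nu+1}}$.

By Lemma \ref{bez}, a given tuple $(t_1,\dots,t_{\nu+1})$ can thus be chosen
for at most $(\nu+1)D_2\rho^\nu$ elements $\theta\in\Theta^*$. It follows that
$$
|\Theta^*|\Big(\frac{|T|}{4Q}\Big)^{\nu+1}\leq(\nu+1)D_2\rho^\nu|T|^{\nu+1}.
$$
With \eqref{D2} this gives $|\Theta^*|\leq Q^{O(n)}|P|/M$, which is the second
part of \eqref{step}. \qed

\section{Proof of Corollaries \ref{C3} and \ref{C4}}

For Corollary \ref{C3}, let $\theta$ be the vector of coefficients of a
polynomial of degree at most $d$, so that $n=\binom{d+2}2$ and $G$ has degree
$d+1$. Put
$$
Q=\lfloor p^{\ve/(4C_0n)}\rfloor,\qquad
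M=\Big(1+\frac1Q\Big)\frac{|P|}p+Q^{-1/2}p .
$$
We may assume that $P\neq\emptyset$ and $Q\geq\max(d+1,n,10)$, as otherwise the
claim is trivial. By Proposition \ref{P2}, at most
$Q^{C_0n+1/2}p\leq|\mathcal C|/Q$ curves of $\mathcal C$ satisfy \eqref{h3}.
Every curve has at most $dp$ rational points. So the average is at most
$$
M+\frac{2dp}Q\leq\frac{|P|}p+O(dpQ^{-1/2}).
$$
The matching lower bound follows by applying this to the complement of $P$ and
using Weil's theorem.

For Corollary \ref{C4}, suppose first that $N:=p^{\ve/2}\geq400$. Fix
$m_0\in I_1$. Among the integers $0\leq s\leq p^\ve/20$, choose a set $S$ of at
least $p^\ve/400\geq N$ elements for which the points $m_0s/p$ lie in one arc
of length $1/20$ in $\mathbb R/\mathbb Z$. For each $m\in I_1$, the points
$ms/p$, $s\in S$, then lie in an arc of length $3/20$. Hence
$$
\sigma(m)=\frac1{|S|}\sum_{s\in S}e_p(-ms)
$$
satisfies $|\sigma(m)|\geq1/2$ on $I_1$. Choose $T$ and $\sigma'$ in the same
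way for $I_2$, and put
$$
\vp(a)=\sum_{m\in I_1}\frac{\alpha_m}{\sigma(m)}e_p(ma),\qquad
\psi(b)=\sum_{n\in I_2}\frac{\beta_n}{\sigma'(n)}e_p(nb).
$$
Then $\|\vp\|_2\|\psi\|_2\leq4p\|\alpha\|_2\|\beta\|_2$. Extending $\alpha$ and
$\beta$ by zero, we have
$$
\sum_{a,b}(U-J)(a,b)\vp(a)\psi(b)
=\sqrt p\sum_{m,n}\alpha_m\beta_nK(m,n)
+\alpha_0\beta_0\big(|\Gamma(\F_p)|-p\big).
$$
Now \eqref{bil} follows from \eqref{op} with $r=2/\ve$ and from Weil's theorem.
If $p^{\ve/2}<400$, use the same identity with $S=T=\{0\}$ and the trivial
bound $\|U-J\|\leq d+1$. \qed

\end{document}
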